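\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\longleftrightarrow}
\newcommand{\dist}{\operatorname{d}}
\newcommand{\capa}{\operatorname{cap}}

\title{Linear growth of the percolation probability\\ for metric graph loop soup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chang, Du and Li proved that the loop soup on a transient quasi-transitive metric graph percolates exactly when its intensity $\alpha$ exceeds $1/2$. We show that on every such graph (including $\Z^d$ for all $d\ge3$) the percolation probability is of order $\alpha-1/2$, and that one-arm probabilities exceed their critical values by at most a constant times $\alpha-1/2$.
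\end{abstract}

\noindent\emph{MSC2020:} 60K35, 82B43.\quad \emph{Keywords:} loop soup, metric graph, critical exponent, cut times.

\section{Introduction and the main result}

A loop soup is a Poisson ensemble of loops of a Markov process, with an intensity parameter $\alpha>0$; see \cite{LW04,LeJ11}. Lupu \cite{Lup16} introduced its metric graph version and identified the clusters at $\alpha=1/2$ with the sign clusters of the Gaussian free field. On transient quasi-transitive graphs these clusters are bounded \cite{Lup16,DPR22}. Chang, Du and Li \cite{CDL24} showed that on these graphs an unbounded cluster appears as soon as $\alpha>1/2$. Their differential inequality also bounds the percolation probability from below by a multiple of $\alpha-1/2$.

The critical soup on $\Z^d$ is by now well understood. Its one-arm probability is known up to constants in every dimension \cite{DW20,CD25,CD24,DPR24,Gao26b} (see also \cite{RSZ26}), and its clusters have a scaling limit for $d=3,4,5$ \cite{CD26}. If the \emph{level} of the free field is varied, the model stays Gaussian and the percolation probability is explicit \cite{DPR23}. If the \emph{intensity} is varied, the Gaussian structure is lost and much less is known. Gao \cite{Gao26a} studied the subcritical phase on $\Z^d$, and M\"onch \cite{Mon26} found the threshold on general metric trees. Makowiec and Sapozhnikov \cite{MS26} computed near-critical exponents for the discrete loop soup on regular trees. To our knowledge, the order of the percolation probability as $\alpha\downarrow1/2$ has not been determined on any $\Z^d$.

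In this paper we determine it on all the graphs covered by the main theorem of \cite{CDL24}. We write $\Pb_\alpha$ for the law of the soup of intensity $\alpha$, and $S(x,r)$ for the set of vertices at graph distance $r$ from $x$.

\begin{thm}\label{thm:main}
Let $\cG$ be a transient quasi-transitive metric graph. There are constants $0<c<C<\infty$, depending only on $\cG$, such that for every vertex $x_o$ and every $\alpha\in[1/2,1]$,
\begin{equation}\label{eq:main}
c\,(\alpha-1/2)\le \Pb_\alpha[x_o\lr\infty]\le C\,(\alpha-1/2).
\end{equation}
Moreover, for every integer $r\ge1$,
\begin{equation}\label{eq:arm}
\Pb_\alpha[x_o\lr S(x_o,r)]\le\Pb_{1/2}[x_o\lr S(x_o,r)]+C\,(\alpha-1/2).
\end{equation}
\end{thm}

The upper bounds are the new part. Thus the exponent $\beta$ for the intensity equals $1$ in every dimension, also below the upper critical dimension $6$, and there is no logarithmic correction in dimension $6$. Combining Theorem \ref{thm:main} with the critical estimates in \cite[Theorem 1.1]{Gao26b} (due to \cite{CD25,CD24,DPR24} for $d\neq6$) gives the following.

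\begin{cor}
On $\Z^d$, uniformly in $\alpha\in[1/2,1]$ and $r\ge2$,
\[
\Pb_\alpha[0\lr S(0,r)]\asymp(\alpha-1/2)+
\begin{cases}r^{-(d-2)/2},&d=3,4,5,\\ r^{-2}(\log r)^{1/2},&d=6,\\ r^{-2},&d\ge7.\end{cases}
\]
\end{cor}

We briefly describe the proof. The soup of intensity $1/2+\eps$ is dominated by the critical clusters joined by rare links. Dynkin's isomorphism turns a sequence of links into a random walk with marked cut times, each link costing a factor $\eps$. On graphs of polynomial growth we construct a function $F$ with two properties: a walk of $n$ steps has $O(F(n))$ cut times, with exponential tails, and the critical one-arm probability at distance $\sqrt n$ is $O(1/F(n))$. Choosing $n$ such that $\eps F(n)$ is a small constant gives the theorem, without our having to compute $F$. On all other graphs a ghost field argument suffices.

Several ideas come from elsewhere. Exploring the cluster of the sphere first is the device of \cite{CDL24}. Controlling the near-critical regime by the number of pivotal points goes back to Kesten \cite{Kes87}, and the typical number of critical pivotal edges on $\Z^d$, $d\ne6$, was found by Cai and Ding \cite{CDcut}. Inserting a path to describe a connection is central to \cite{Wer25}, and \cite{Gao26b} uses Dynkin's isomorphism to relate the capacity of the cluster to an escape probability. Bounding one-arm probabilities through capacities originates in \cite{DW20,DPR23}, and the weighted one-arm probability below is from \cite{CD24}. The ghost field argument is modelled on \cite{AB87,BA91}.

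\section{Preliminaries}

\subsection{The graph and the random walk}

As in \cite{CDL24}, $\cG$ is obtained from a connected, locally finite weighted graph $(V,E,\lambda)$ by giving the edge $xy$ length $1/(2\lambda_{xy})$, and the weight-preserving automorphisms have finitely many orbits on $V$. Constants $c,C$ depend only on $\cG$ and may change from line to line. We write $\dist$ for the graph distance, $B(x,r)$ for balls in $V$, and $\lambda_x=\sum_y\lambda_{xy}$. Intervals of times are sets of integers.

Let $X$ be the walk with steps $p(x,y)=\lambda_{xy}/\lambda_x$, law $P_x$, heat kernel $p_n$ and Green's function $G(x,y)=\lambda_y^{-1}\sum_np_n(x,y)$. For $A\subset\cG$, the cardinality $|A|$ and the capacity $\capa(A)=\sum_{y\in A\cap V}\lambda_yP_y[X_t\notin A\ \forall t\ge1]$ refer to the vertices of $A$. One of the following holds; see \cite[Sections 5 and 14]{Woe00}.
\begin{itemize}
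\item[(P)] There is an integer $d\ge3$ such that $|B(x,r)|\asymp r^d$ and, for $n\ge\max(1,\dist(x,y))$,
\begin{equation}\label{eq:hk}
p_n(x,y)\le Cn^{-d/2}e^{-c\dist(x,y)^2/n},\qquad (p_n+p_{n+1})(x,y)\ge cn^{-d/2}e^{-C\dist(x,y)^2/n}.
\end{equation}
\item[(S)] The growth is superpolynomial and $\sup_{x,y}p_n(x,y)$ decays faster than any power of $n$. In this case we set $d=8$.
\end{itemize}
Put $g(m)=(1+m)^{1-d/2}$. In both cases $\sum_{n\ge m}p_n(x,y)\le Cg(m)$. In case (P) we use the usual consequences of \eqref{eq:hk}. We have $G(x,y)\asymp(1+\dist(x,y))^{2-d}$ and $\capa(B(x,r))\le Cr^{d-2}$. The walk stays in a ball of radius $r$ for $t$ steps with probability at most $Ce^{-ct/r^2}$. There is $C_0\ge1$ such that, with $r_n=\lceil C_0\sqrt n\rceil$, the walk from $x$ reaches $S(x,r_n)$ by time $n$ with probability at most $1/10$.

\begin{lem}\label{lem:lag}
For finite $A\subset V$ and $\ell\ge1$, we have $\sum_{y\in A}P_y[X_t\notin A\ \forall t\ge\ell]\le C\ell\capa(A)$. In case {\rm(P)}, if $A\subset B(x,r)$ and $n\ge2\ell$, then
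\[
\sum_{y\in A}P_y[X_t\notin A\ \forall t\in[\ell,n]]\le C\ell\,(1+r^2/n)\capa(A).
\]
\end{lem}
\begin{proof}
Let $\capa_n(A)=\sum_{z\in A}\lambda_zP_z[X_t\notin A\ \forall t\in[1,n]]$. Decompose at the last visit to $A$ before time $\ell$. By reversibility, the two sums are at most $C\ell\capa(A)$ and $C\ell\capa_{\lceil n/2\rceil}(A)$. In case (P), from any starting point the walk visits $B(x,r)$ after time $m$ with probability at most $Cg(m)r^{d-2}$, which is at most $1/2$ for some $m\le Cr^2$. Hence, again by reversibility,
\begin{align*}
n\capa_n(A)&\le\sum_{z\in V}\lambda_zP_z[X\text{ hits $A$ by time }n]\\
&\le2\sum_{z\in V}\lambda_zP_z[\text{the last visit to $A$ is in }[0,n+m]]=2(n+m+1)\capa(A).\qedhere
\end{align*}
\end{proof}

\subsection{The critical soup and Dynkin's isomorphism}

We refer to \cite[Section 2]{Lup16} for the construction of the soup. At any intensity, its trace on $V$ is the continuous-time random walk loop soup, and its clusters are the components of the set where its occupation field is positive.

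Call a compact, possibly empty set $K\subset\cG$ \emph{admissible} if each of its components contains a vertex. Let $\bP^K$ be the law of the loops of the critical soup that avoid $K$, and $\bP=\bP^\emptyset$. Let $L$ be the occupation field and $\cC_x$ the cluster of $x$. Giving independent signs to the clusters turns $\sqrt{2L}$ into the free field $\phi$ with zero boundary values on $K$, and $\bP^K[x\lr y]\le CG(x,y)$ for $x,y\in V$ \cite[Theorem 1 and Proposition 5.2]{Lup16}. We set
\[
w_x=1+|\phi_x|=1+\sqrt{2L_x}.
\]
By \cite[Theorem 1.1 and Lemma 3.4]{DPR22}, under $\bP$ all clusters are bounded and the metric graph capacity of $\cC_x$ has Laplace transform $u\mapsto\bP[|\phi_x|\ge\sqrt{2u}]$. That capacity dominates ours, so for $x\in V$ and $u,t>0$,
\begin{equation}\label{eq:cap}
\bE^K[1-e^{-u\capa(\cC_x)}]\le C\sqrt u,\qquad \bE^K[\capa(\cC_x)\wedge t]\le C\sqrt t .
\end{equation}
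We freely use the FKG inequality for Poisson processes and the spatial Markov property. The latter says that if we reveal the clusters meeting a given admissible set, and $K'$ is the closure of their union with that set and $K$, then the remaining loops have law $\bP^{K'}$.

Let $\gamma$ be the Brownian motion on $\cG$, with embedded walk $X$. Its $t$-th \emph{sojourn} runs from its arrival at $X_t$ to its last visit to $X_t$ before it reaches $X_{t+1}$. Given $X$, the sojourns are independent. The $t$-th one is a Poisson process of excursions from $X_t$ that reach no other vertex, run up to local time $\tau_t/\lambda_{X_t}$, where $\tau_t$ is a standard exponential variable. Write $\gamma[a,b]$ for the part of $\gamma$ from the start of sojourn $a$ to the end of sojourn $b$. Under $\bP^K_x$, the soup has law $\bP^K$ and $\gamma$ is independent of it, starts at $x$, and is \emph{not} killed on $K$. We let
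\[
\cC(a,b)=\text{the closure of the union of $\gamma[a,b]$ and all clusters that meet it},
\]
which is empty if $b<a$. Every vertex of $\cC(a,b)$ lies in a cluster meeting $B(X_t,1)$ for some $t\in[a,b]$, or is itself such an $X_t$.

Let $Q^K_{xy}=\lambda_y^{-1}\sum_{n\ge0}P_x[\gamma[0,n]\in\cdot\,;\,X_n=y,\ \gamma[0,n]\cap K=\emptyset]$. Suppose that $\Psi\ge0$ is a function of $L$ that vanishes unless $x_i\lr y_i$ for each $i\le k$, in $k$ distinct clusters. Then
\begin{equation}\label{eq:dynkin}
\bE^K\Big[\prod_i|\phi_{x_i}\phi_{y_i}|\,\Psi(L)\Big]=\int\prod_iQ^K_{x_iy_i}(d\gamma_i)\,\bE^K\Big[\Psi\Big(L+\sum_iL^{\gamma_i}\Big)\Big],
\end{equation}
where $L^{\gamma_i}$ is the local time of $\gamma_i$. Indeed, the absolute values can be removed, since signs are constant on clusters. Dynkin's isomorphism \cite{BFS82,Dyn84} then gives a sum over pairings of the $2k$ points, and every other pairing contributes zero.

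\begin{lem}\label{lem:dec}
If $\Psi\ge0$ is a decreasing function of a set of vertices and $x,y\in V$, then
\[
\sum_{n\ge0}\bE^K_x\big[\Psi(\cC(0,n));\,X_n=y,\ \gamma[0,n]\cap K=\emptyset\big]\le C\,\bE^K[\Psi(\cC_x);\,y\in\cC_x].
\]
\end{lem}
\begin{proof}
Discard the part of the walk before its last visit to $x$, and then the part after its first visit to $y$. This can only increase $\Psi$, and the discarded closed walks have total weight at most $C$. So we may restrict the sum to walks visiting $x$ only at time $0$ and $y$ only at time $n$. Let $L'=L+L^{\gamma[0,n]}$, and condition on everything except the soup, $\tau_0$ and $\tau_n$. Both $\Psi(\cC(0,n))1\{\gamma[0,n]\cap K=\emptyset\}$ and $(L'_xL'_y)^{-1/2}$ are decreasing in these variables, and the second has mean at least $c$. By FKG we may insert the second factor at the cost of a constant. Now apply \eqref{eq:dynkin}.
\end{proof}

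\begin{lem}\label{lem:bias}
Let $x\in V$, $A\subset V$, and let $K$ be admissible. Then $\bE^K[w_x^3;\,x\lr A]\le C\,\bP^K[x\lr A]$. Consequently, if $\zeta$ is the first time at which $X_\zeta\lr A$, then for $t>0$,
\begin{equation}\label{eq:bias}
\bE^K_x[w_{X_\zeta}^3;\,\zeta<\infty]\le C,\qquad \bE[|\phi_x|;\,\capa(\cC_x)\ge t]\le Ct^{-1/2}.
\end{equation}
\end{lem}
\begin{proof}
We may assume $x\notin A\cup K$. Given $L_x=l$, the loops through $x$ consist of a Poisson process of excursions with intensity proportional to $l$, independent of the other loops \cite{LeJ11}. Hence $f(l)=\bP^K[x\lr A\mid L_x=l]$ is a mixture of functions $1-e^{-la}$, and is increasing and concave. Also $L_x$ is $\sigma$ times a Gamma$(1/2)$ variable, for some $\sigma\le C$. The first claim follows from $f(l)\le(1+l/\sigma)f(\sigma)$ and $\bP^K[x\lr A]\ge cf(\sigma)$.

For the first bound in \eqref{eq:bias}, condition on $X$, reveal the clusters of $X_0,X_1,\dots$ in turn, and apply the first claim at each step. For the second, let $A$ be an independent random interlacement set at level $1/t$, which misses a finite set $A'$ with probability $e^{-\capa(A')/t}$ \cite{Tei09}, and use \eqref{eq:cap}.
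\end{proof}

\subsection{Links and routes}

From now on $\alpha=1/2+\eps$ with $0<\eps\le1/4$. Let $\mathcal P$ be the discrete loop soup of intensity $\eps$. This is the Poisson process in which a rooted loop $(v_0,\dots,v_n=v_0)$, $n\ge2$, has intensity $\frac\eps n\prod_jp(v_j,v_{j+1})$.

\begin{lem}\label{lem:dom}
The soup of intensity $\alpha$ can be coupled with a critical soup, an independent copy of $\mathcal P$ and a set of edges $\mathcal S$ as follows. Given the critical soup and $\mathcal P$, the edges $xy$ belong to $\mathcal S$ independently, with probability $1-e^{-C\eps w_xw_y}$. Every edge covered by the soup of intensity $\alpha$ is covered by the critical soup, belongs to $\mathcal S$, or has an endpoint on a loop of $\mathcal P$.
\end{lem}
\begin{proof}
Split the loops visiting at least two vertices into independent parts of intensities $1/2$ and $\eps$. The second part gives $\mathcal P$. The loops visiting only the vertex $x$ contribute local time $\Gamma_\alpha/\lambda_x$ at $x$, where $\Gamma_\alpha$ is a Gamma$(\alpha)$ variable. The density $f_\alpha(s)=2s^{2\alpha-1}e^{-s^2}/\Gamma(\alpha)$ of $\sqrt{\Gamma_\alpha}$ satisfies $|\partial_\alpha f_\alpha(s)|\le C(1+|\log s|)f_\alpha(s)$. Integrating over $(0,t)$ if $t\le1$, and over $(t,\infty)$ otherwise, gives $|\partial_\alpha\int_0^tf_\alpha|\le Cf_\alpha(t)$. So the quantiles of $\sqrt{\Gamma_\alpha}$ are Lipschitz in $\alpha$. Under the quantile coupling, the occupation field $L^\alpha$ at intensity $\alpha$ therefore satisfies $\sqrt{L_x^\alpha}\le\sqrt{L_x}+C\eps$ at every vertex not visited by $\mathcal P$.

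Given these data, the edges not crossed by a loop are covered independently. We compute the probability $q_\alpha$ that such an edge $xy\simeq[0,\rho]$ is not covered, following \cite{Lup16} for $\alpha=1/2$. The loops inside the edge and the excursions from $x$ have as occupation field a squared Bessel bridge of dimension $2\alpha$ from $L^\alpha_x$ to $0$ \cite{Lup18}. Let $s$ be its first zero. By the time change of bridges and the law of Bessel hitting times \cite{GJY03}, $\rho s/(\rho-s)$ has the law of $L_x^\alpha/(2\Gamma_{1-\alpha})$. The excursions from $y$ miss $s$ with probability $\exp(-L_y^\alpha s/(2\rho(\rho-s)))$. With $z=\lambda_{xy}(L^\alpha_xL_y^\alpha)^{1/2}$ we get
\[
q_\alpha(z)=\frac1{\Gamma(1-\alpha)}\int_0^\infty t^{-\alpha}e^{-t-z^2/t}\,dt,\qquad q_{1/2}(z)=e^{-2z}.
\]
The probability density proportional to $t^{-1/2}e^{-t-z^2/t}$ has mean $z+1/2$. Jensen's inequality for $t^{-\eps}$ thus gives $q_\alpha(z)\ge e^{-2z-C\eps(1+z)}$. If $\mathcal P$ visits neither $x$ nor $y$, this is at least $q_{1/2}(\lambda_{xy}\sqrt{L_xL_y})\,e^{-C\eps w_xw_y}$, and the coupling follows.
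\end{proof}

From now on, ``cluster'' means cluster of the critical soup.

\begin{defn}
A \emph{link} is a nearest-neighbour path $\eta$ with $|\eta|\ge1$ steps of one of two kinds. Either it is an edge of $\mathcal S$, or, after possibly deleting its first vertex, its last vertex or both, it is a nonempty arc of a loop of $\mathcal P$, run in either direction. A \emph{route} from $x_0=x_o$ to $A\subset V$ is a sequence of $k\ge0$ links, $\eta_i$ going from $y_{i-1}$ to $x_i$, such that $\cC_i:=\cC_{x_i}$ contains $y_i$ for $i<k$ and $\cC_k$ meets $A$. A route is \emph{minimal} if it minimizes first $k$ and then $\sum_i|\eta_i|$.
\end{defn}

By Lemma \ref{lem:dom}, if $x_o\lr A$ at intensity $\alpha$, then there is a route to $A$.

\begin{lem}\label{lem:route}
A minimal route has the following properties.
\begin{itemize}
\item[\rm(a)] The clusters $\cC_0,\dots,\cC_k$ are distinct and only $\cC_k$ meets $A$. The links visit no cluster meeting $A$ before the last vertex of $\eta_k$.
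\item[\rm(b)] After its first vertex, $\eta_i$ avoids $\cC_{i-1}$, and so do all later links.
\item[\rm(c)] If $v$ is a vertex of $\eta_i$ at least two steps from both ends, then the clusters meeting $B(v,1)$ are different from $\cC_i,\dots,\cC_k$ and contain no vertex of $\eta_{i+1},\dots,\eta_k$.
\item[\rm(d)] The links come from distinct loops and edges, and each arc used has at most half as many steps as its loop.
\end{itemize}
\end{lem}
\begin{proof}
A subpath of a link, with at least one step, is a link. So a failure of (a) or (b) lets us delete or shorten a link. In (c), every vertex of $B(v,1)$ is reached from $y_{i-1}$ by a link shorter than $\eta_i$, so a failure again gives a better route. For (d), any two distinct vertices within distance one of a loop are joined by a single link, and we may always use a shortest arc.
\end{proof}

Let $p(\eta)$ be the product of the transition probabilities along $\eta$. The expected number of loops of $\mathcal P$ that contain a given arc $\beta$ from $u$ to $v$ and have at least $2|\beta|$ steps is at most $\eps p(\beta)\sum_{n\ge|\beta|}p_n(v,u)\le C\eps p(\beta)g(|\beta|)$. By the Mecke formula, given the critical soup, prescribed paths $\eta_1,\dots,\eta_k$ are therefore links satisfying (d) with probability at most
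\begin{equation}\label{eq:mecke}
\prod_{i=1}^kC\eps\,w_{y_{i-1}}w_{x_i}\,g(|\eta_i|)\,p(\eta_i).
\end{equation}

\subsection{From routes to cut times}

\begin{defn}
Under $\bP^K_x$, and for $\ell\ge2$, a time $s\in[a,b]$ is an \emph{$\ell$-cut time of $[a,b]$} if
\[
X_t\notin K\cup\cC(a+2,s-2)\quad\text{for all }t\in[s+\ell,b].
\]
Their number is $N_\ell(a,b)$. For $\ell=2$ we say \emph{cut time} and write $N(a,b)$.
\end{defn}

We often use the following two observations.
\begin{itemize}
\item[(M1)] An $\ell$-cut time of $[a,b]$ is an $\ell$-cut time of every subinterval containing it.
\item[(M2)] Let $K'\supset K$, and suppose that $X$ avoids $K'$ during $[a+2,b]$. Then the cut times of $[a,b]$ remain cut times when $K$ is replaced by $K'$ and the loops meeting $K'$ are removed.
\end{itemize}

Suppose that $K\supset S(x_o,r)$ and $x_o\notin K$. Under $\bP^K_{x_o}$, let $\zeta$ be the first time with $X_\zeta\in K$, and put $b=\zeta-1$. A \emph{chain of order $k$} is a sequence $0=u_0\le u_1\le\dots\le u_{2k}\le b$ in which each $u_{j+1}$ is a cut time of $[u_j,b]$. Define
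\[
Z_k=\sum_{\text{chains of order }k}\ \prod_{i=1}^kg(u_{2i}-u_{2i-1}),\qquad
\Xi=\max_{0\le a\le b}\ \sum_{s\text{ cut time of }[a,b]}g(b-s),
\]
with $Z_0=1$.

\begin{prop}\label{prop:spine}
Let $K$ be the closure of the union of the clusters meeting $S(x_o,r)$. For $k\ge0$, the probability that there is a minimal route to $S(x_o,r)$ with $k+1$ links is at most
\[
(C\eps)^{k+1}\,\bE_{x_o}\big[w_{X_\zeta}\,Z_k\,\Xi;\ x_o\notin K\big].
\]
\end{prop}
\begin{proof}
Condition on $K$ and the loops in it. By \eqref{eq:mecke}, the probability is at most
\[
(C\eps)^{k+1}\sum_{\eta_1,\dots,\eta_{k+1}}w_{x_{k+1}}\prod_{i=1}^{k+1}g(|\eta_i|)p(\eta_i)\ \bE^K\Big[\prod_{i=0}^kw_{x_i}w_{y_i};\,D\Big].
\]
Here $D$ is the event that $x_i\lr y_i$ for all $i\le k$, that $x_{k+1}\in K$, and that (a)--(c) hold. It depends only on the occupation field.

If $x_i\ne y_i$, write $w_{x_i}w_{y_i}=|\phi_{x_i}\phi_{y_i}|(1+|\phi_{x_i}|^{-1})(1+|\phi_{y_i}|^{-1})$. If $x_i=y_i$, use $w_{x_i}^2\le2+2\phi_{x_i}^2$ and expand. By \eqref{eq:dynkin}, each factor $|\phi_{x_i}\phi_{y_i}|$ becomes a path $\gamma_i$ from $x_i$ to $y_i$ that avoids $K$. If there is no such factor for the index $i$, let $\gamma_i$ be the walk with no steps at $x_i$. Concatenate $\gamma_0,\eta_1,\gamma_1,\dots,\gamma_k,\eta_{k+1}$, and supply independent sojourns wherever they are missing. By (a), the resulting walk first hits $K$ at its last step. Let $[u_{2i},u_{2i+1}]$ be the time interval of $\gamma_i$.

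The event $D$ now refers to the field $L+\sum_iL^{\gamma_i}$, whose clusters contain those of the soup. The vertices of $\cC(u_{2i}+2,u_{2i+1}-2)$ lie in $\cC_i$. Those of $\cC(u_{2i-1}+2,u_{2i}-2)$ lie in the clusters described in (c). Hence (a)--(c) imply that $u_{j+1}$ is a cut time of $[u_j,b]$ for all $j\le2k$. We keep only this consequence of $D$.

This event does not depend on the sojourns at the times $u_j$. For $x_i\ne y_i$, the remaining factor is at most $C(1+\tau_{u_{2i}}^{-1/2})(1+\tau_{u_{2i+1}}^{-1/2})$. These holding times are all distinct, so they integrate to at most $C^{k+1}$. Summing over the paths gives an expectation under $\bP^K_{x_o}$ of a sum over $u_1,\dots,u_{2k+1}$. The sum of $g(\zeta-u_{2k+1})$ over $u_{2k+1}$ is at most $\Xi$, and the remaining sum is at most $Z_k$.
\end{proof}

\section{Proof of the main result}

We assume (P) in Sections \ref{sec:scale}--\ref{sec:chains} and (S) in Section \ref{sec:super}.

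\subsection{The scale function and the critical one-arm probability}\label{sec:scale}

Run $X$ from $x$ until the time $H$ at which it hits $S(x,r)$, and use only the loops avoiding $S(x,r)$. Set
\[
U_{x,r}=\capa(\cC(0,H-1)),\qquad T(r)=\inf\Big\{t:\ \max_x\bP_x[U_{x,r}>t]\le\tfrac1{10}\Big\}.
\]
Then $T$ is nondecreasing and $c\le T(r)\le Cr^{d-2}$. Moreover $\bP_x[U_{x,r}>T(r)]\le1/10$ for all $x$, and $\bP_z[U_{z,r}\ge T(r)]\ge1/10$ for all $z$ in some orbit $O_r$.

\begin{lem}\label{lem:growth}
For $R\ge r\ge1$,
\[
\bP_x\big[U_{x,R}<c(R/r)^{1/2}T(r)\big]\le Ce^{-cR/r}\qquad\text{and}\qquad T(R)\ge c(R/r)^{1/2}T(r).
\]
\end{lem}
\begin{proof}
We may assume that $R/r$ is large, and then the first claim implies the second. Let $\rho$ be such that every vertex is within distance $\rho$ of every orbit. Put $r'=r+\rho+1$ and $k=\lfloor R/(3r')\rfloor-1$. For $1\le j\le k$, make the following trial when the walk first hits $S(x,3jr')$. We ask that it move within $\rho$ steps to some $z\in O_r$, and that the set $A_j$ defining $U_{z,r}$ for the walk from then on have capacity at least $T(r)$.

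The trials use disjoint time intervals and loops in disjoint regions. So each succeeds with conditional probability at least $c$, and at least $ck$ of them succeed with probability at least $1-e^{-ck}$. The normalized equilibrium measure of a successful $A_j$ has energy at most $1/T(r)$. The mutual energy of two of these measures is at most $C(r|i-j|)^{2-d}\le C/(T(r)|i-j|)$. Their average therefore has energy at most $C\log k/(kT(r))$, and so $U_{x,R}\ge cT(r)k/\log k$.
\end{proof}

Define
\[
F(n)=\min_{1\le m\le n}\frac nm\sqrt{T(r_m)}.
\]
This function is nondecreasing, and for $m\le n$,
\begin{equation}\label{eq:F}
c\Big(\frac nm\Big)^{1/8}\le\frac{F(n)}{F(m)}\le\frac nm,\qquad cn^{1/8}\le F(n)\le Cn^{(d-2)/4}.
\end{equation}
To check monotonicity and the first inequality, let $j$ be the minimizer for $n$. If $j\le m$, then $F(m)\le(m/n)F(n)$. If $j>m$, use $F(m)^2\le T(r_m)\le T(r_j)$ and Lemma \ref{lem:growth}. The other inequalities follow directly.

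\begin{prop}\label{prop:arm}
For all $x\in V$ and $R\ge1$, $\Pb_{1/2}[x\lr S(x,R)]\le C/F(R^2)$.
\end{prop}
\begin{proof}
By FKG it suffices to bound $u(R)=\max_x\bE[|\phi_x|;\,x\lr S(x,R)]$. Let $R$ be large, $A=S(x,R)$ and $S'=S(x,\lfloor R/2\rfloor)$. Let $r=\lfloor\delta R\rfloor$, where the constant $\delta$ is so small that a walk from $S'$ avoids $B(x,r)$ forever with probability at least $1/2$. Let $K$ be the union of the edges with both ends in $B(x,r)$.

With $\sigma=\sum_{a\in A\cap\cC_x}|\phi_a|$ we have $1\{x\lr A\}=\sum_{a\in A}1\{x\lr a\}|\phi_a|/\sigma$. By \eqref{eq:dynkin}, for $t>0$,
\[
\bE[|\phi_x|;\,x\lr A,\ \capa(\cC_x)<t]=\sum_{a\in A}\int Q^\emptyset_{xa}(d\gamma)\,\bE\big[\sigma^{-1};\,\capa(\cC_x)<t\big],
\]
where on the right $\sigma$ and $\cC_x$ are computed from $L+L^\gamma$. Cut $\gamma$ at its first visit to $S(x,r)$, and at its first visit $z$ to $S'$ after its last visit to $K$.

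The event $\{\capa(\cC_x)<t\}$ implies $\{U_{x,r}<t\}$, which depends only on the first part of $\gamma$ and the loops inside $K$. The middle parts have total weight at most $2$, because continuing each of them by a walk that avoids $K$ forever gives disjoint events. Finally, $\sigma^{-1}$ increases if we compute it from the last part of $\gamma$ and the loops avoiding $K$ only. Summing over $a$ and the last part then gives, by \eqref{eq:dynkin} again, $\bE^K[|\phi_z|;\,z\lr A]\le u(\lceil R/2\rceil)$. Together with \eqref{eq:bias}, this yields
\[
u(R)\le Ct^{-1/2}+2\max_x\bP_x[U_{x,r}<t]\;u(\lceil R/2\rceil).
\]
Take $t=T(r_m)$ with $m=\lfloor c_1R^2\rfloor$. By Lemma \ref{lem:growth}, the probability above is at most $1/16$ if the constant $c_1$ is small. By \eqref{eq:F}, $\sqrt t\ge F(m)\ge cF(R^2)$ and $F(R^2)\le4F(\lceil R/2\rceil^2)$. So $v(R)=u(R)F(R^2)$ satisfies $v(R)\le C+v(\lceil R/2\rceil)/2$, and is bounded.
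\end{proof}

\subsection{The number of cut times}

The following estimate is the core of the proof. Its uniformity in $K$ is what allows us to restart the walk after revealing clusters.

\begin{prop}\label{prop:cut}
For all admissible $K$, $x\in V$, $\ell\ge2$, $n\ge1$ and $t\ge0$,
\[
\bP^K_x\Big[\max_{b\le n}N_\ell(0,b)\ge t\,\ell F(n)\Big]\le2e^{-ct}.
\]
\end{prop}
\begin{proof}
Fix $\ell$. For an interval $J$ put $N^*(J)=\max_{b\in J}N_\ell(\min J,b)$. Let $M(n)$ be the smallest integer $M\ge1$ with $\sup_{K,x}\bP^K_x[N^*([0,n])\ge M]\le1/2$. Note that $M(n)\le n+2$.

\emph{Step 1: exponential tails.} Let $\sigma$ be the first $b$ with $N_\ell(0,b)\ge M(n)$. Since $N_\ell(0,b)\le N_\ell(0,b-1)+1$, we have $N_\ell(0,\sigma)=M(n)$. To determine $\sigma$ we reveal only $X_0,\dots,X_\sigma$ and what lies in $K'=K\cup\cC(2,\sigma-2)$. Given this information and $X_{\sigma+1}$, the walk from time $\sigma+1$ and the loops avoiding $K'$ have law $\bP^{K'}_{X_{\sigma+1}}$. For $b>\sigma$, at most $M(n)$ of the $\ell$-cut times of $[0,b]$ are in $[0,\sigma]$, by (M1). The others are $\ell$-cut times of $[\sigma+1,b]$ relative to $K'$. By induction on $j$,
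\begin{equation}\label{eq:tail}
\bP^K_x[N^*([0,n])\ge jM(n)]\le2^{-j}.
\end{equation}
Splitting $[0,n]$ into intervals of $m$ points and using (M1), \eqref{eq:tail} and Markov's inequality, we also get
\begin{equation}\label{eq:sub}
M(n)\le C(n/m)M(m),\qquad 1\le m\le n.
\end{equation}

\emph{Step 2: a recursion.} We claim that for integers $n\ge\nu\ge2$ and $m=\lceil n/\nu\rceil$,
\begin{equation}\label{eq:rec}
M(n)\le C\nu^2\ell\sqrt{T(r_n)}+C(\log\nu)^2M(m).
\end{equation}
This is clear if $m<4\ell$, so assume $m\ge4\ell$. Split $[0,n]$ into at most $\nu+1$ consecutive \emph{windows} of $m$ points, the last possibly shorter. Call a window \emph{clean} if $X$ stays at distance at least $2$ from $K\cap V$ during it. As $K$ is admissible, $\gamma$ avoids $K$ during a clean window.

Let $S=S(x,r_n)$, and let $\cC'(\cdot,\cdot)$ be formed from the loops avoiding $K\cup S$. For a window $J$ starting at time $a$, let $Y_J$ be the number of $s\ge a+2$ with the following three properties:
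\begin{itemize}
\item $\gamma[a+2,s]$ avoids $K\cup S$ and $X_{a+2}\in B(x,r_n)$;
\item $\capa(\cC'(a+2,s))\le T(r_n)$;
\item $X$ avoids $\cC'(a+2,s)$ during $[s+\ell+2,s+m]$.
\end{itemize}
The last two conditions give a decreasing function of $\cC'(a+2,s)$. Lemmas \ref{lem:dec} and \ref{lem:lag}, followed by \eqref{eq:cap}, give
\[
\bE^K_x[Y_J]\le C\ell\Big(1+\frac{r_n^2}m\Big)\sup_z\bE^{K\cup S}\big[\capa(\cC_z)\wedge T(r_n)\big]\le C\nu\ell\sqrt{T(r_n)}.
\]

Regard the soup as part of a soup on all of $\cG$. Each of the following five events has probability at least $9/10$.
\begin{enumerate}
\item $X$ does not hit $S$ by time $n$.
\item $U_{x,r_n}\le T(r_n)$.
\item $\sum_JY_J\le C\nu^2\ell\sqrt{T(r_n)}$.
\item $N^*(J)\le CM(m)\log\nu$ for every window $J$.
\item Every interval during which $X$ avoids $K$ contains at most $C\log\nu$ windows that are not clean.
\end{enumerate}
For the fourth, use \eqref{eq:tail} and a union bound. For the fifth, consider the first time in each window that is not clean at which $X$ is in $K$ or adjacent to $K\cap V$. With conditional probability at least $c$, the walk is in $K$ then or one step later. So a run of $j$ consecutive failures occurs with probability at most $(\nu+1)(1-c)^j$.

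Assume all five events, and let $b\le n$. If $s_0$ is the first $\ell$-cut time of $[0,b]$, then $X$ avoids $K$ during $[s_0+\ell,b]$. Among the windows meeting $[s_0,b]$, call the first two, the last two, and those that are not clean \emph{exceptional}. There are at most $C\log\nu$ of them. By (M1) each contains at most $CM(m)\log\nu$ of the $\ell$-cut times of $[0,b]$.

Any other window $J$ meeting $[s_0,b]$ is clean and ends before time $b-m$. If $s\in J$ is an $\ell$-cut time of $[0,b]$ and $s\ge\min J+4$, then $s-2$ is counted in $Y_J$, by the first two events. So $J$ contains at most $Y_J+4$ such times. This proves \eqref{eq:rec}.

\emph{Step 3: conclusion.} By Lemma \ref{lem:growth}, $\sqrt{T(r_m)}\le C\nu^{-1/8}\sqrt{T(r_n)}$ in \eqref{eq:rec}. Fix $\nu$ so large that $(\log\nu)^2\nu^{-1/8}$ is small. Induction on $n$ then gives $M(n)\le C\ell\sqrt{T(r_n)}$. By \eqref{eq:sub}, $M(n)\le C\ell F(n)$, and \eqref{eq:tail} finishes the proof.
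\end{proof}

\subsection{Summing over chains}\label{sec:chains}

Fix $\kappa=1/24$. Sums over $m$ in this subsection run over powers of two. By \eqref{eq:F},
\begin{equation}\label{eq:sum}
\sum_mg(m)m^\kappa F(m)<\infty,\qquad\sum_mg(m)F(m)^{3/2}<\infty .
\end{equation}
A long link gives a pair of cut times with weight $g$. To count such pairs, define for an interval $J$
\[
W(J)=\sum_{s\le t\text{ in }J}g(t-s)\,1\{s\text{ is a cut time of }J,\ t\text{ is a cut time of }[s,\max J]\}.
\]
The terms with $t=s$ show that $W(J)$ is at least the number of cut times of $J$.

\begin{lem}\label{lem:W}
For every $q\ge1$ there is $C_q$ such that $\|W([0,n])\|_q\le C_qF(n)$ under every $\bP^K_x$.
\end{lem}
\begin{proof}
Let $B_m$ be the number of cut times $s$ of $[0,n]$ with $N(s,(s+2m)\wedge n)>m^\kappa F(m)$. Grouping the pairs according to $t-s\in[m,2m)$, and using (M1) and \eqref{eq:sum}, we get
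\[
W([0,n])\le CN(0,n)+\sum_mmB_m .
\]
Fix $s$, and reveal $X_0,\dots,X_s$ and $K'=K\cup\cC(2,s-2)$. If $s$ is counted in $B_m$, then by (M2) the defining inequality also holds relative to $K'$. By Proposition \ref{prop:cut} this has conditional probability at most $2e^{-cm^\kappa}$. In addition, the walk must avoid $K'$ during $[s+2m,n]$. So $s$ is counted with conditional probability at most $2e^{-cm^\kappa}h$, where
\[
h=\max_{y\in B(X_s,2m)}P_y[X_t\notin K'\ \forall t\in[0,n-s-2m]].
\]
Let $\ell=4m^2+1$. By \eqref{eq:hk}, the walk is at the maximizing $y$ at time $s+\ell-1$ or $s+\ell$ with probability at least $cm^{-d}$. So $s$ is an $\ell$-cut time of $[0,n]$ with conditional probability at least $cm^{-d}h$. Summing over $s$ and using Proposition \ref{prop:cut},
\[
\bE^K_x[B_m]\le Ce^{-cm^\kappa}m^d\,\bE^K_x[N_\ell(0,n)]\le Ce^{-cm^\kappa}m^{d+2}F(n).
\]
Since $B_m\le N(0,n)$, Cauchy--Schwarz gives $\bE^K_x[B_m^q]\le\bE^K_x[B_m]^{1/2}\,\bE^K_x[N(0,n)^{2q-1}]^{1/2}$. Hence $\sum_mm\|B_m\|_q\le C_qF(n)$.
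\end{proof}

\begin{lem}\label{lem:Z}
Let $K\supset S(x_o,r)$ be admissible, with $x_o\notin K$. Under $\bP^K_{x_o}$, we have $\|Z_k\|_3\le(CF(r^2))^k$ for all $k\ge0$.
\end{lem}
\begin{proof}
Let $n=r^2$ and $\Theta(m)=(n/m)^\kappa F(m\wedge n)$. A \emph{dyadic interval} is one of the form $[i2^j,(i+1)2^j)$. The \emph{level} of an interval $I$ is the smallest $\Lambda\in\{1,2,4,\dots\}$ such that $W(J)\le\Lambda\Theta(|J|)$ for all dyadic $J\subset I$.

Every interval is a disjoint union of dyadic intervals, at most two of each size. By \eqref{eq:F}, $\Theta(2^j)$ decays geometrically as $2^j$ moves away from $n$ in either direction. Therefore
\begin{equation}\label{eq:theta}
\sum_m\Theta(m)\le CF(n),\qquad\sum_m\Theta(m)^{1/2}\le CF(n)^{1/2}.
\end{equation}
Likewise, by (M1), an interval $I$ of level at most $\Lambda$ has at most $C\Lambda n^\kappa F(|I|)$ cut times.

\emph{Step 1: a deterministic bound.} Fix $a\le b$. Consider the pairs $s\le t$ such that $s$ is a cut time of $[a,b]$, $t$ is a cut time of $[s,b]$, and $[a,s]$ and $[s,t]$ have levels at most $\Lambda$ and $\Lambda'$. We claim that over these pairs
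\begin{equation}\label{eq:pairs}
\sum g(t-s)\le C\Lambda\Lambda'F(n).
\end{equation}
Let $s^*$ be the largest $s$ that occurs, and decompose $[a,s^*]$ into dyadic intervals $J$ as above. The pairs lying in a single $J$ contribute at most $\sum_JW(J)\le C\Lambda F(n)$.

Now consider the pairs with $s\in J$, $t>\max J$ and $t-s\in[m,2m)$. Here $s$ is one of the last $2m$ points of $J$. So the number of choices of $s$ is at most
\[
\Lambda\min\{Cn^\kappa F(m),\Theta(|J|)\}\le C\Lambda\big(n^\kappa F(m)\Theta(|J|)\big)^{1/2}.
\]
Given $s$, all the possible $t$ are cut times of $[s,t^*]$, where $t^*$ is the largest of them. So there are at most $C\Lambda'n^\kappa F(m)$ choices of $t$. By \eqref{eq:sum} and \eqref{eq:theta}, these pairs contribute at most $C\Lambda\Lambda'n^{3\kappa/2}F(n)^{1/2}$ in total. Since $n^{3\kappa}=n^{1/8}\le CF(n)$, this proves \eqref{eq:pairs}.

For $\boldsymbol\Lambda=(\Lambda_0,\dots,\Lambda_{2k-1})$, let $E_{\boldsymbol\Lambda}$ be the event that in some chain of order $k$ each $[u_j,u_{j+1}]$ has level exactly $\Lambda_j$. Applying \eqref{eq:pairs} $k$ times, starting from the last pair, gives
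\begin{equation}\label{eq:Zk}
Z_k\le(CF(n))^k\sum_{\boldsymbol\Lambda}1_{E_{\boldsymbol\Lambda}}\prod_j\Lambda_j .
\end{equation}

\emph{Step 2: high levels are unlikely.} Call a dyadic interval $J$ \emph{$\Lambda$-heavy} if $W(J)>\Lambda\Theta(|J|)/2$. Start the walk in $B(x_o,r)$ at any time $a_0$, and let $K'$ be any admissible set. We claim that the expected number of dyadic $J\subset[a_0,\infty)$ that are $\Lambda$-heavy relative to $K'$, and such that the walk stays in $B(x_o,r)$ up to time $\max J$, is at most $C\Lambda^{-6}$.

Indeed, the expected number of dyadic intervals of size $m$ that begin before the walk leaves the ball is at most $C(1+n/m)$. We apply Lemma \ref{lem:W} with $q=48$ at the start of each. If $m\le n$, the interval is heavy with conditional probability at most $C\Lambda^{-48}(m/n)^2$. If $m>n$, the walk must also stay in the ball for $m-1$ steps, and Cauchy--Schwarz gives the bound $C\Lambda^{-24}(m/n)^{48}e^{-cm/n}$. Summing over $m$ proves the claim.

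On $E_{\boldsymbol\Lambda}$, for each $j$ with $\Lambda_j\ge2$ there is a $\Lambda_j$-heavy $J_j\subset[u_j,u_{j+1}]$. The value $W(J_j)$ is determined by the path during $J_j$ and the loops in $\cC(\min J_j+2,\max J_j-2)$. The walk avoids this set during $[u_{j+1}+2,b]$, because $u_{j+1}$ is a cut time of $[u_j,b]$. By (M2), each $J_j$ is therefore still heavy when the sets belonging to the earlier intervals are added to $K$. Take a union bound over the intervals $J_j$ and reveal these sets in order. The Markov property and the claim give
\[
\bP^K_{x_o}[E_{\boldsymbol\Lambda}]\le\prod_{j:\,\Lambda_j\ge2}C\Lambda_j^{-6}.
\]
Inserting this in \eqref{eq:Zk}, we get $\|Z_k\|_3\le(CF(n))^k\big(1+\sum_{\Lambda=2,4,\dots}C\Lambda^{-1}\big)^{2k}$, as required.
\end{proof}

\begin{lem}\label{lem:Xi}
In the setting of Lemma \ref{lem:Z}, $\|\Xi\|_3\le C$.
\end{lem}
\begin{proof}
Let $V_m(t)$ be the maximum of $N(a',b')$ over $t\le a'\le b'\le t+2m$, and let $t_m=(b-2m)^+$. By (M1), $\Xi\le1+\sum_mg(m)V_m(t_m)$.

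Fix $t$. Proposition \ref{prop:cut} and a union bound over $a'$ show that, given $X_0,\dots,X_t$, we have $V_m(t)>m^\kappa F(m)$ with probability at most $Cme^{-cm^\kappa}$. Now either $t_m=0$, or $t_m$ is a time before $\zeta$ at which $X$ is within distance $2m+1$ of $K\cap V$. From such a position, the walk hits $K$ within $Cm^2$ steps with probability at least $cm^{-d}$, by \eqref{eq:hk}. So the expected number of such times is at most $Cm^{d+2}$. Hence
\[
\bP^K_{x_o}[V_m(t_m)>m^\kappa F(m)]\le Cm^{d+3}e^{-cm^\kappa}.
\]
Since $V_m\le2m+1$, we get $\|V_m(t_m)\|_3\le Cm^\kappa F(m)$, and \eqref{eq:sum} concludes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{eq:arm} in case {\rm(P)}]
Apply H\"older's inequality in Proposition \ref{prop:spine}, together with \eqref{eq:bias} and Lemmas \ref{lem:Z} and \ref{lem:Xi}. This gives a constant $C_1$ such that
\[
\Pb_\alpha[x_o\lr S(x_o,r)]\le\Pb_{1/2}[x_o\lr S(x_o,r)]+C\eps\sum_{k\ge0}\big(C_1\eps F(r^2)\big)^k.
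\]
Let $\xi$ be the largest integer $r\ge1$ with $C_1\eps F(r^2)\le1/2$. If there is none, then $\eps\ge c$ and there is nothing to prove. For $r\le\xi$ the display gives \eqref{eq:arm}. By \eqref{eq:F}, $F(\xi^2)\ge F((\xi+1)^2)/4\ge c/\eps$. So for $r>\xi$, Proposition \ref{prop:arm} gives
\[
\Pb_\alpha[x_o\lr S(x_o,r)]\le\Pb_\alpha[x_o\lr S(x_o,\xi)]\le C/F(\xi^2)+C\eps\le C\eps.\qedhere
\]
\end{proof}

\subsection{Superpolynomial growth}\label{sec:super}

We now assume (S), so that $g(m)=(1+m)^{-3}$. Write $\|\cC\|=\sum_{y\in\cC\cap V}w_y$.

\begin{lem}\label{lem:ghost}
For $0<h\le1$, all admissible $K$ and all $x\in V$, $\ \bE^K[w_x(1-e^{-h\|\cC_x\|})]\le C\sqrt h$.
\end{lem}
\begin{proof}
By monotonicity we may take $K=\emptyset$. Let $\chi(h)=\max_x\sum_{t\ge0}\bE_x[e^{-h|\cC(0,t)|}]$, which is finite by Lemma \ref{lem:dec}. Fix $\ell$, and split each term according to whether $X$ visits $\cC(0,t)$ at some time $t'\ge t+\ell$.

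By Lemmas \ref{lem:dec} and \ref{lem:lag}, the part with no such visit is at most $C\ell\,\bE[\capa(\cC_x)e^{-h|\cC_x|}]$. As $\capa(\cC_x)\le C|\cC_x|$, this is at most $C\ell h^{-1/2}$ by \eqref{eq:cap}.

If there is such a visit, then $X_{t'}\lr B(X_s,1)$ in the soup for some $s\le t$. Given $\gamma$, this event is increasing and has probability at most $CG(X_s,X_{t'})$. Also $e^{-h|\cC(0,t)|}\le e^{-h|\cC(0,s)|}$, and the latter is decreasing in the soup. We apply FKG and the Markov property at time $s$, with $j=t'-s$ and $\sum_yp_j(z,y)G(y,z)\le Cg(j)$. This part is then at most $C\chi(h)\sum_{j\ge\ell}(j+1)g(j)\le C\chi(h)/\ell$. Taking $\ell$ to be a large constant gives $\chi(h)\le Ch^{-1/2}$.

The $h$-derivative of $\bE[w_x(1-e^{-h\|\cC_x\|})]$ is at most $\sum_y\bE[w_xw_ye^{-h|\cC_x|};\,x\lr y]$. The term $y=x$ is bounded. By \eqref{eq:dynkin}, the other terms sum to at most
\[
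C\sum_{t\ge1}\bE_x\big[(1+\tau_0^{-1/2})(1+\tau_t^{-1/2})e^{-h|\cC(1,t-1)|}\big]\le C(1+\chi(h)).
\]
Integrating over $h$ finishes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{eq:arm} in case {\rm(S)}]
Given the critical soup, colour each vertex $y$ green independently with probability $1-e^{-hw_y}$. Let $A=S(x_o,r)$, and consider a minimal route to the union of $A$ and the green vertices. Its clusters $\cC_0,\dots,\cC_k$ are distinct, and all but the last contain no green vertex and miss $A$.

Use \eqref{eq:mecke} and reveal the clusters in order. The sum of $g(|\eta|)p(\eta)$ over all paths from a given vertex is at most $C$. So a cluster with no green vertex, together with the link leaving it, contributes a factor of at most
\[
\rho:=C\eps\sup_{K,x}\bE^K\big[w_x\|\cC_x\|e^{-h\|\cC_x\|}\big]\le C\eps h^{-1/2}.
\]
Here we used $se^{-hs}\le(1-e^{-hs})/h$ and Lemma \ref{lem:ghost}. By the same lemma, routes with $k$ links whose last cluster has a green vertex contribute at most $C\sqrt h\,\rho^k$.

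Suppose instead that $\cC_k$ meets $A$ and $k\ge1$. Reveal $\cC_0,\dots,\cC_{k-2}$, which gives a factor $\rho^{k-1}$, and let $K_0$ be the closure of their union. Treat $\cC_{k-1}$ and $\eta_k$ under $\bP^{K_0}$ as in the proof of Proposition \ref{prop:spine} for one link, dropping the cut time condition. With $\zeta$ as in Lemma \ref{lem:bias}, they contribute at most
\[
C\eps\sup_x\bE^{K_0}_x\Big[w_{X_\zeta}\sum_{s<\zeta}g(\zeta-s);\,\zeta<\infty\Big]\le C\eps
\]
by \eqref{eq:bias}. Altogether,
\[
\Pb_\alpha[x_o\lr A]\le\Pb_{1/2}[x_o\lr A]+C(\sqrt h+\eps)\sum_{k\ge0}\rho^k .
\]
Choose $h=(C_2\eps)^2$ with $C_2$ so large that $\rho\le1/2$. If this gives $h>1$, then $\eps\ge c$ and there is nothing to prove.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have proved \eqref{eq:arm} for $\eps\le1/4$, and it is trivial for larger $\eps$. Critical clusters are bounded, so letting $r\to\infty$ gives the upper bound in \eqref{eq:main}.

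The lower bound is essentially in \cite{CDL24}. Add to the critical soup each pair of adjacent edges independently with probability $p<1/2$. By \cite[Proposition 7 and the proof of Theorem 1]{CDL24}, $x_o$ is then in an unbounded cluster with probability at least $cp$. For each pair, the loops that cover these two edges and no other have measure at least $c$, and these sets of loops are disjoint. So a soup of intensity $\eps$ dominates this percolation with $p=c\eps$.
\end{proof}

\begin{rem}
1) The theorem does not extend to graphs with killing. Suppose that $\cG$ carries a nonzero killing measure on $V$ and is quasi-transitive together with it. Lemmas \ref{lem:dom} and \ref{lem:route} and the bound \eqref{eq:mecke} hold with the same proofs, and $p_n$ now has exponentially small total mass. The last display in the proof of Lemma \ref{lem:ghost}, with $h=0$, shows that $\bE^K[w_x\|\cC_x\|]\le C$. Revealing the clusters of a minimal route in order then bounds the expected number of vertices in the cluster of $x_o$ at intensity $1/2+\eps$ by $C\sum_k(C\eps)^k$. So the threshold is strictly larger than $1/2$. This covers $\Z^2$ with constant killing, a case raised in \cite[Remark 9]{CDL24}.

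2) Our estimates hold only up to constants, and only for $\alpha\ge1/2$. We end with two questions that they leave open. Does $\Pb_\alpha[x_o\lr\infty]/(\alpha-1/2)$ converge as $\alpha\downarrow1/2$? On $\Z^d$ with $d=3,4,5$, is the length $|\alpha-1/2|^{-2/(d-2)}$, at which the one-arm probability leaves its critical behaviour for $\alpha>1/2$, also the crossover length for $\alpha<1/2$?
\end{rem}

\end{document}
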